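\documentclass[12pt, leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\seteq}{\mathbin{:=}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\hA}{\widehat{\mathcal{A}}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calI}{\mathcal{I}}
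\newcommand{\calM}{\mathcal{M}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\scrC}{\mathscr{C}}
\newcommand{\ttb}{\mathtt{b}}
\newcommand{\ttc}{\mathtt{c}}
\newcommand{\ttB}{\mathtt{B}}
\newcommand{\TT}{\boldsymbol{T}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\New}{\mathsf{N}}
\newcommand{\sfD}{\mathsf{D}}
\newcommand{\la}{\lambda}
\newcommand{\dv}{\operatorname{\underline{dim}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\LT}{lt}
\DeclareMathOperator{\tr}{tr}
\newcommand{\bna}{\begin{enumerate}[{\rm (a)}]}
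\newcommand{\ee}{\end{enumerate}}

\title[Newton polytopes of global bases]{Newton polytopes of global bases\\ of bosonic extensions and unipotent cells}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{17B37, 13F60, 16G20}

\begin{document}

\begin{abstract}
Bosonic extensions and unipotent cells have global bases, and their cluster structures also give them theta bases. We prove that the two bases have the same Newton polytopes in every cluster. This holds for bosonic extensions of simply-laced finite type and for unipotent cells of every symmetrizable Kac--Moody type. The main step is the valuative independence of the generic cluster characters of any finite-dimensional Jacobian algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The bosonic extension $\hA$ of a quantum group has a global basis \cite{KKOP24a}, which is permuted by the braid symmetries $\TT_i$ \cite{KKOP24b}. Kashiwara, Kim, Oh and Park proved that this braid group action is faithful in finite type \cite{KKOP25b}. They also proved that, in simply-laced finite type, the subalgebra $\hA(\ttb)$ attached to a positive braid $\ttb$ is a quantum cluster algebra whose cluster monomials lie in the global basis \cite{KKOP25a}. The same statement for quantum unipotent cells, which goes back to a conjecture of Fomin and Zelevinsky, is proved in \cite{KKKO18,Qin17,Qin20}.

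These results do not describe the basis elements that are not cluster monomials, such as the classes of imaginary simple modules. Cluster theory offers two other bases to compare them with: the theta functions $\vartheta_p$ of \cite{GHKK18} and the generic characters $\psi_p$ of \cite{GLS12,Pla13}. The three bases are already different for the Kronecker quiver. Fei conjectured that theta functions, generic characters and triangular bases nevertheless have the same Newton polytopes \cite[Conjecture~5.11]{Fei23}. Global bases are the main examples of triangular bases \cite{Qin17,Qin20}.

Each basis element is known to have a highest and a lowest term in every cluster, and each of these terms determines it \cite{Qin17,KK19,FO20,Qin24}. This accounts for two vertices of its Newton polytope. The supports of triangular bases of rank two are studied in \cite{Li23}. The geometric character formula of Hernandez and Leclerc \cite{HL16} gives the whole expansion for cluster monomials (see \cite{CFM26}), but it fails for imaginary modules. On the other side, Cheung, Magee, Mandel and Muller \cite{CMMM25} proved that theta functions are \emph{valuatively independent}: their leading monomials are pairwise distinct for every monomial order.

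In this paper, we prove that the global basis, specialized at $q=1$, can be labeled as $\{G_p\}$ in every cluster so that
\[
\New(G_p)=\New(\vartheta_p),
\]
where $\New$ denotes the Newton polytope (Theorem~\ref{thm:main}). This holds for all $\hA(\ttb)$ of simply-laced finite type and for all unipotent cells of symmetrizable type. In symmetric types these are also the polytopes of the generic characters, so that Fei's conjecture holds for these algebras. In particular, the global basis is valuatively independent and all its vertex coefficients are $1$. For a simply-laced quantum loop algebra, we obtain the Newton polytope of the $q$-character of every simple module in the Hernandez--Leclerc category. Such a module is determined by its leading monomial for an arbitrary monomial order (Corollary~\ref{cor:qchar}).

The proof has two steps. First, we show that the generic characters of every finite-dimensional Jacobian algebra are valuatively independent (Theorem~\ref{thm:generic}). The argument follows a leading term through the walls of a path of stability conditions. At each wall, the $3$-Calabi--Yau property makes a certain top Chern class positive, and this recovers the leading term on one side of the wall from the one on the other side. For quivers with a reddening sequence, it follows that $\New(\psi_p)=\New(\vartheta_p)$ and that the generic pairing conjecture \cite[Conjecture~5.8]{Fei23} holds (Corollary~\ref{cor:Fei}). Second, we bound the polytope of a global basis element by a generic polytope, using vanishing cycles and singular supports. The first step then forces this bound to be an equality. The second step uses Lie theory, and we do not settle Fei's conjecture for the triangular bases of arbitrary quivers.

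\section{Cluster algebras and their bases}

In this section, we fix notation and state the known results that we use. All varieties and algebras are over $\CC$, unless a quantum parameter appears. For a Laurent polynomial $u=\sum c_ax^a$, its Newton polytope is $\New(u)\seteq\conv\{a\mid c_a\ne0\}$.

\subsection{Theta functions}
Let $J=J_{\rm ex}\sqcup J_{\rm fr}$ be a finite set, with $J_{\rm ex}=\{1,\dots,n\}$. A seed consists of a cluster $(x_j)_{j\in J}$ and an integer $J\times J_{\rm ex}$-matrix $\tB$ whose principal part $B$ is skew-symmetrizable. We always assume that $\tB$ has rank $n$. We write $\calU$ for the upper cluster algebra, with the frozen variables inverted.

A \emph{reddening sequence} is a sequence of mutations after which all $c$-vectors are negative. Its existence is preserved by mutation and by $B\mapsto-B$ (see \cite{Mul16,Qin24}).

\begin{theorem}[{\cite{GHKK18,CMMM25}, see also \cite{Qin24}}]\label{thm:theta}
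Assume that there is a reddening sequence. Then the theta functions $\vartheta_p$ $(p\in\Z^J)$ form a basis of $\calU$ which does not depend on the seed. Moreover:
\bna
\item $\vartheta_p=x^p\sum_{v\in\Z_{\ge0}^n}c_vx^{\tB v}$ with $c_v\in\Z_{\ge0}$ and $c_0=1$.
\item\label{it:VI} $\New(\sum c_p\vartheta_p)$ is the convex hull of the $\New(\vartheta_p)$ with $c_p\ne0$.
\item\label{it:hom} $\New(\vartheta_{kp})=k\,\New(\vartheta_p)$ for $k\in\Z_{>0}$.
\ee
\end{theorem}

Here \eqref{it:VI} is the valuative independence theorem of \cite{CMMM25}. Part \eqref{it:hom} follows from the reciprocity $\mathrm{val}_a(\vartheta_p)=\mathrm{val}_p(\vartheta^\vee_a)$ proved there, since the right-hand side is homogeneous in $p$.

\subsection{Generic characters}\label{ss:generic}
Assume that $B=(b_{jk})$ is skew-symmetric. Let $Q$ be a quiver on $J_{\rm ex}$ with
\[
b_{jk}=\#\{j\to k\}-\#\{k\to j\}.
\]
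Let $\calW$ be a potential on $Q$ whose Jacobian algebra $A$ is finite-dimensional \cite{DWZ08}. A \emph{module} is a finite-dimensional $A$-module, viewed as a representation of $Q$. The class $[P]\in\Z^n$ of a projective module $P$ is defined by $\dim\Hom(P,Z)=[P]\cdot\dv Z$.

For $g\in\Z^n$, choose projective modules with $[P_0]-[P_1]=g$, and put $M_f\seteq\Coker f$ for $f\in H\seteq\Hom(P_1,P_0)$. Let $\Gr^v(M)$ be the projective variety of quotients of $M$ with dimension vector $v$. The Euler characteristics $\chi(\Gr^v(M_f))$ and the polytope
\[
\sfD(g)\seteq\conv\{v\mid\Gr^v(M_f)\ne\emptyset\}
\]
are constant for $f$ in a dense open subset $H^\circ\subset H$. They depend only on $g$ \cite{DF15,Pla13}. For $p\in\Z^J$, the \emph{generic character} is
\begin{equation}\label{eq:psi}
\psi_p\seteq x^p\sum_v\chi(\Gr^v(M_f))\,x^{\tB v},\qquad\text{where }g=-p|_{J_{\rm ex}}\text{ and }f\in H^\circ .
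\end{equation}

\begin{theorem}[{\cite[Theorem~5.2.2]{Qin24}}]\label{thm:Qin}
If $\calW$ is non-degenerate and there is a reddening sequence, then $\{\psi_p\}_{p\in\Z^J}$ is a basis of $\calU$.
\end{theorem}

\subsection{Bosonic extensions}\label{ss:boson}
Let $\g$ be of simply-laced finite type, with index set $I$ and positive braid monoid $\ttB^+=\langle\sigma_i\rangle_{i\in I}$. We write $i\sim j$ for adjacent vertices of the Dynkin diagram. The bosonic extension $\hA$ has generators $f_{i,m}$ $(i\in I,\ m\in\Z)$, subject to $q$-Serre and $q$-boson relations. Let $\hA_{<0}$ and $\hA_{\ge0}$ be the subalgebras generated by the $f_{i,m}$ with $m<0$ and $m\ge0$, respectively. For $\ttb\in\ttB^+$, put $\hA(\ttb)\seteq\TT_\ttb\hA_{<0}\cap\hA_{\ge0}$. Let $\bbA(\ttb)$ be the complexified specialization of its integral form at $q^{1/2}=1$.

Choose $\epsilon\colon I\to\{0,1\}$ with $\epsilon_i\ne\epsilon_j$ for $i\sim j$, and put $\ttc\seteq\prod_{\epsilon_i=0}\sigma_i\prod_{\epsilon_i=1}\sigma_i$. Let $\scrC_\ell$ be the category of finite-dimensional modules over the quantum loop algebra of $\g$ introduced in \cite{HL10}. Its simple modules $L(m)$ are labeled by the monomials $m$ in the variables
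\begin{equation}\label{eq:Y}
Y_{i,k}\qquad(i\in I,\ 0\le k\le2\ell+1,\ k\equiv\epsilon_i\bmod2).
\end{equation}

\begin{theorem}[{\cite{KKOP24a,KKOP24b,KKOP25a}, \cite{SW21}}]\label{thm:boson}
Let $\ttb\in\ttB^+$.
\bna
\item\label{it:word} The algebra $\bbA(\ttb)$ is a skew-symmetric cluster algebra of full rank. Every word for $\ttb$ gives a cluster, whose $k$-th variable depends only on the first $k$ letters.
\item There is a reddening sequence. Inverting the frozen variables in $\bbA(\ttb)$ gives the upper cluster algebra $\calU(\ttb)$.
\item The global basis of $\hA$ restricts to a basis of $\bbA(\ttb)$, which is stable under multiplication by frozen variables.
\item\label{it:HL} There is an isomorphism $\bbA(\ttc^{\ell+1})\simeq\CC\otimes K(\scrC_\ell)$ which sends the global basis to the classes of simple modules, and the cluster structure to that of \cite{HL10,HL16}.
\ee
\end{theorem}

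Part \eqref{it:HL} rests on \cite{HL15,Nak04}. Dividing the global basis of $\bbA(\ttb)$ by monomials in the frozen variables gives a basis $\bfG$ of $\calU(\ttb)$.

\subsection{Unipotent cells}\label{ss:cell}
Let $\g$ be a symmetrizable Kac--Moody algebra and $N$ its positive unipotent group, with one-parameter subgroups $x_i(t)$. Let $w=s_{i_r}\cdots s_{i_1}$ be a reduced expression. The map $(t_k)\mapsto x_{i_r}(t_r)\cdots x_{i_1}(t_1)$ gives birational coordinates $t_1,\dots,t_r$ on the cell $N^w\seteq N\cap B_-wB_-$. By the global basis of $\CC[N]$ we mean the upper global basis, or dual canonical basis, at $q=1$.

\begin{theorem}\label{thm:cell}\hfill
\bna
\item\label{it:ansatz} {\rm(\cite{GLS11,GLS12,GY21,Oya19,Qin20})} The ring $\CC[N^w]$ is an upper cluster algebra of full rank with a reddening sequence. One of its clusters is related to $(t_k)$ by an invertible monomial change of variables.
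\item\label{it:restr} {\rm(\cite{Kim12,KO21})} The non-zero restrictions of global basis elements to $N^w$ are linearly independent, and their set is stable under multiplication by frozen variables. Dividing them by frozen monomials gives a basis $\bfG$ of $\CC[N^w]$. One gets the same $\bfG$ from the global basis of the subalgebra $\CC[N(w)]\subset\CC[N]$, the specialization of $A_q(\mathfrak n(w))$.
\item\label{it:string} {\rm(\cite{Kas93})} In the coordinates $(t_k)$, the lexicographically largest monomial of an element of $\bfG$ has coefficient $1$.
\ee
\end{theorem}

\section{Valuative independence}

In this section, we collect formal properties of leading terms. An \emph{order} is an injective group homomorphism $\la\colon\Z^J\to\R$. For a non-zero Laurent polynomial $u$, let $\LT_\la(u)=c\,x^a$ be its term with the largest $\la(a)$. The exponents $a$ which arise in this way are the vertices of $\New(u)$.

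\begin{definition}
A Laurent polynomial is \emph{monic} if its coefficients at all vertices of its Newton polytope are $1$. A family $(u_i)$ of non-zero Laurent polynomials is \emph{valuatively independent} if, for every order $\la$, the exponents of the $\LT_\la(u_i)$ are pairwise distinct.
\end{definition}

Valuative independence is equivalent to the condition
\begin{equation}\label{eq:VI}
\New\Bigl(\sum c_iu_i\Bigr)=\conv\bigcup_{c_i\ne0}\New(u_i)\qquad\text{for all finite sums.}
\end{equation}
Indeed, distinct leading monomials cannot cancel, while two equal ones cancel in a suitable linear combination.

\begin{lemma}\label{lem:compare}
Let $(u_i)$ be a valuatively independent family with span $V$.
\bna
\item\label{it:incl} Let $(b_i)$ be a linearly independent family in $V$ with the same index set, such that $\New(b_i)\subset\New(u_i)$ for all $i$. Then there are $c_i\in\CC^\times$ with $\LT_\la(b_i)=c_i\LT_\la(u_i)$ for all $\la$. In particular, $\New(b_i)=\New(u_i)$ and $(b_i)$ is valuatively independent.
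\item\label{it:two} Every valuatively independent basis of $V$ has a unique labeling $(b_i)$ such that $\New(b_i)=\New(u_i)$ for all $i$.
\ee
\end{lemma}

\begin{proof}
\eqref{it:incl} Write $j\preccurlyeq i$ if $\New(u_j)\subset\New(u_i)$. Since leading exponents are distinct, this is a partial order and each set $\{j\mid j\preccurlyeq i\}$ is finite. By \eqref{eq:VI}, we have $b_i=\sum_{j\preccurlyeq i}c_{ij}u_j$. On each of these finite sets the transition matrix is triangular and invertible, so $c_{ii}\ne0$. For $j\prec i$, the leading exponent of $u_j$ lies in $\New(u_i)$ and differs from that of $u_i$, hence it is smaller. Thus $\LT_\la(b_i)=c_{ii}\LT_\la(u_i)$.

\smallskip\noindent
\eqref{it:two} Let $b$ be an element of the basis. The two transition matrices are mutually inverse, so there is an $i$ such that $u_i$ occurs in $b$ and $b$ occurs in $u_i$. Then \eqref{eq:VI} gives $\New(b)=\New(u_i)$. The same holds with the two bases exchanged, and distinct elements of either basis have distinct polytopes.
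\end{proof}

\begin{lemma}\label{lem:seed}
If a family in $\calU$ is valuatively independent in one seed, then it is so in every seed. The same holds for the property of being monic.
\end{lemma}

\begin{proof}
Let $x'$ be a mutation of the cluster $x$, and let $\la$ be an order for $x$. By the exchange relation, there is $L\in\GL(\Z^J)$ with $\LT_\la(x'_j)=x^{Le_j}$ for all $j$. Leading terms are multiplicative, so they extend to rational functions, and $\LT_\la(x'^a)=x^{La}$. Suppose that the expansion of $u\in\calU$ in $x'$ has leading term $c\,x'^a$ for the order $\la\circ L$. Then its expansion in $x$ has leading term $c\,x^{La}$ for $\la$. Both assertions follow.
\end{proof}

\section{Generic characters}

In this section, we prove the following theorem. We keep the notation of \S\ref{ss:generic}. The potential may be degenerate, and no reddening sequence is assumed.

\begin{theorem}\label{thm:generic}
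The generic characters $(\psi_p)_{p\in\Z^J}$ of a finite-dimensional Jacobian algebra are monic and valuatively independent. Their Newton polytopes are $\New(\psi_p)=p+\tB\,\sfD(g)$, where $g=-p|_{J_{\rm ex}}$.
\end{theorem}

\subsection{Extremal quotients}\label{ss:extremal}
The construction in this subsection is standard (see \cite{BKT14,Fei23}). Let $\theta\in\Q^n$, and write $\theta(Z)\seteq\theta\cdot\dv Z$. A module $Z$ is \emph{semistable} if $\theta(Z)=0$ and $\theta\ge0$ on all its submodules. Kernels of maps between semistable modules are semistable.

Let $f\in H^\circ$ and $M=M_f$. The submodules of $M$ on which $\theta$ is minimal are closed under sums and intersections. Let $U$ be the largest one and $U^+$ the smallest one. Put
\begin{equation}\label{eq:ses}
F\seteq M/U,\quad F^+\seteq M/U^+,\quad S\seteq U/U^+,\qquad 0\to S\to F^+\to F\to0 .
\end{equation}
Then $S$ is semistable. Moreover, $\theta$ is positive on non-zero submodules of $F$, negative on non-zero quotients of $U^+$, and non-positive on quotients of $U$. Hence, for every semistable $Z$,
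\begin{equation}\label{eq:vanish}
\Hom(U^+,Z)=\Hom(Z,F)=\Hom(U^+,F)=\Hom(U,F)=0 .
\end{equation}
Put $\rho=(1,\dots,1)$. For small $\varepsilon>0$, the vectors $\dv F$ and $\dv F^+$ are the unique points of $\sfD(g)$ maximizing $\theta-\varepsilon\rho$ and $\theta+\varepsilon\rho$, respectively. So they are vertices, and they do not depend on $f$.

If $\theta$ has a unique maximum $d$ on $\sfD(g)$, then $U=U^+$. Therefore
\begin{equation}\label{eq:point}
\text{$\Gr^d(M_f)$ is a single point for every vertex $d$ of $\sfD(g)$.}
\end{equation}

\subsection{The Calabi--Yau property}
Let $\Gamma$ be the complete Ginzburg dg algebra of $(Q,\calW)$. We use the following facts from \cite{Kel11,KY11}. The dg algebra $\Gamma$ lies in non-positive degrees, and $H^0\Gamma=A$. Modules are perfect over $\Gamma$. For a perfect $X$ and a module $Z$, there is a bifunctorial duality
\begin{equation}\label{eq:CY}
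\Ext^i(Z,X)\simeq\Ext^{3-i}(X,Z)^* .
\end{equation}
Here and below, $\Ext$ is taken over $\Gamma$. For two modules and $i\le1$, it agrees with $\Ext_A$. We write $\hom$ and $\ext^i$ for dimensions.

For a perfect $X$, the object $\overline X\seteq A\otimes^{\mathbf L}_\Gamma X$ is a bounded complex of projective modules, and $\Hom_A(\overline X,Z)$ computes $\Ext^*(X,Z)$. Let $[X]\in\Z^n$ be the class of $\overline X$. Then
\[
\langle X,Z\rangle\seteq\sum_i(-1)^i\ext^i(X,Z)=[X]\cdot\dv Z .
\]
Evaluating on simple modules gives $[Z]=B\dv Z$ for a module $Z$ regarded as a $\Gamma$-module. In particular $\langle Z,Z\rangle=0$. A projective module $P$ lifts to a summand $\widehat P$ of a free $\Gamma$-module. The symbol $[P]$ keeps its meaning from \S\ref{ss:generic}, so that $[P]=[\widehat P]$.

\subsection{A dimension estimate}
Let $\Rep_d$ be the variety of $A$-module structures on $\bigoplus_i\CC^{d_i}$, with the action of $\GL_d=\prod_i\GL_{d_i}$. For $Z\in\Rep_d$, put
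\[
\delta(Z)\seteq\dim_Z\Rep_d-\dim\GL_d ,
\]
where $\dim_Z$ is the local dimension at $Z$.

\begin{lemma}\label{lem:vertex}
After shrinking $H^\circ$, the following holds. Let $f\in H^\circ$, and let $Z=P_0/\Omega$ be a quotient of $M_f$ whose dimension vector $d$ is a vertex of $\sfD(g)$.
\bna
\item\label{it:dim} $\delta(Z)=-g\cdot d$.
\item\label{it:onto} The map $\Hom(\Omega,Z)\to\Hom(P_1,Z)$, $\phi\mapsto\phi f$, is surjective.
\item\label{it:near} Every module near $Z$ in $\Rep_d$ is a quotient of $M_{f_1}$ for some $f_1\in H^\circ$.
\ee
\end{lemma}

\begin{proof}
Let $\calQ=\Gr^d(P_0)$ with its reduced structure, and put
\[
\calI\seteq\{(f,\pi)\in H\times\calQ\mid\pi f=0\}.
\]
Since $P_1$ is projective, $\calI$ is a vector bundle over $\calQ$ of rank $\dim H-[P_1]\cdot d$. By \eqref{eq:point}, the projection $\calI\to H$ is bijective over $H^\circ$. As we are in characteristic zero, we may shrink $H^\circ$ so that it is an isomorphism over $H^\circ$, for each of the finitely many vertices $d$. Then $\dim_\pi\calQ=[P_1]\cdot d$ at the point $\pi\colon P_0\to Z$.

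The variety $\calQ$ is the free quotient by $\GL_d$ of an open subset of $\Rep_d\times\,\CC^{[P_0]\cdot d}$. This gives \eqref{it:dim}. It also gives \eqref{it:near}, since $\calI\to\calQ$ is open. Finally, every $\dot f\in H$ lifts to a tangent vector of $\calI$ at $(f,\pi)$. Its second component is a map $\phi\in\Hom(\Omega,Z)$ with $\phi f=\pi\dot f$. Every map $P_1\to Z$ has the form $\pi\dot f$, which proves \eqref{it:onto}.
\end{proof}

\begin{lemma}\label{lem:estimate}
In the notation of \eqref{eq:ses}, with $v=\dv S$, we have
\[
\delta(S)\ge-(g-B\dv F^+)\cdot v .
\]
\end{lemma}

\begin{proof}
Write $F=P_0/\Omega$ and $F^+=P_0/\Omega^+$, and consider
\[
\Hom(\Omega,F)\to\Hom(\Omega^+,F)\to\Hom(P_1,F).
\]
The second map has kernel $\Hom(U^+,F)=0$. The composite has kernel $\Hom(U,F)=0$, and it is surjective by Lemma~\ref{lem:vertex}\,\eqref{it:onto}. Hence both maps are bijective. It follows that
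\begin{equation}\label{eq:FF}
\hom(F,F)-\ext^1(F,F)=g\cdot\dv F,
\end{equation}
and that $\Ext^1(F,F)\to\Ext^1(F^+,F)$ is surjective. So the connecting map $\Ext^1(S,F)\to\Ext^2(F,F)$ of \eqref{eq:ses} is injective. By \eqref{eq:CY}, its transpose is, up to sign, the connecting map $\Ext^1(F,F)\to\Ext^2(F,S)$, which is therefore surjective. We also have $\Ext^3(F,S)=\Hom(S,F)^*=0$. The long exact sequence of $\Ext^*(F,-)$ and \eqref{eq:FF} now give
\begin{equation}\label{eq:FF+}
\hom(F,F^+)-\ext^1(F,F^+)=\langle F,S\rangle+g\cdot\dv F .
\end{equation}

Put $d=\dv F^+$ and $e=d\cdot\dv F$. Let $R\subset\Rep_d$ consist of the module structures which preserve the subspace underlying $S$. Let $G\subset\GL_d$ be the stabilizer of this subspace, so that $\dim G=\dim\GL_v+e$. The map $\GL_d\times^GR\to\Rep_d$ is proper. Its fiber over $F^+$ is one point by \eqref{eq:point}. Its image contains a neighborhood of $F^+$, by Lemma~\ref{lem:vertex}\,\eqref{it:near} and \eqref{eq:ses} applied to $f_1$. Hence
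\[
\delta(F^+)\le\dim_{F^+}R-\dim G .
\]
Consider the fiber through $F^+$ of the restriction map $R\to\Rep_v$. Its tangent vectors are derivations $A\to\Hom_\CC(F,F^+)$ which vanish on the idempotents of the vertices. These derivations form a space of dimension $e-\hom(F,F^+)+\ext^1(F,F^+)$. Therefore
\[
\delta(F^+)\le\delta(S)-\hom(F,F^+)+\ext^1(F,F^+).
\]
By Lemma~\ref{lem:vertex}\,\eqref{it:dim} and \eqref{eq:FF+}, we get $\delta(S)\ge\langle F,S\rangle-g\cdot v$. This is the assertion, since $\langle F,S\rangle=\langle F^+,S\rangle$.
\end{proof}

\subsection{Crossing a wall}
Let $g'\in\Z^n$ be a second vector. We mark by a prime the objects attached to $g'$ and the same $\theta$.

\begin{proposition}\label{prop:wall}
If $g-B\dv F^+=g'-B\dv F'^+$, then $\dv S=\dv S'$. Consequently $g-B\dv F=g'-B\dv F'$.
\end{proposition}

\begin{proof}
Put $v=\dv S$. By symmetry, it suffices to find a submodule of $S'$ with dimension vector $v$. We may assume $v\ne0$. Choose an injective module $E$ and embeddings $j\colon F^+\to E$ and $j'\colon F'^+\to E$. Let $P$ be the projective module such that $\Hom(Z,E)=\Hom(P,Z)^*$ for all modules $Z$.

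\smallskip\noindent
(i) \emph{A moduli space.} Consider the pairs $(Z,\iota)$, where $Z$ is semistable with dimension vector $v$, $\iota\in\Hom(Z,E)$, and $\Ker\iota$ contains no non-zero semistable submodule. Add to $Q$ a vertex $\infty$ and $[P]_i$ arrows $i\to\infty$ for each $i$, with no new relations. A module $Z$ with a map to $E$ is a representation of dimension vector $(v,1)$ of the resulting finite-dimensional algebra. Our conditions say that it is stable for the weight
\[
(d,c)\longmapsto\theta\cdot d+\varepsilon\,\rho\cdot(cv-d),\qquad0<\varepsilon\ll1,
\]
and no representation of dimension vector $(v,1)$ is strictly semistable for this weight. By \cite{Kin94}, the pairs have a projective fine moduli space $\calM$. We give it the reduced structure, and write $\calZ=\bigoplus_i\calZ_i$ for the universal module. It is the free quotient by $\GL_v$ of an open subset of $\Rep_v\times\,\CC^{[P]\cdot v}$. Let $y=(S,j|_S)\in\calM$. Lemma~\ref{lem:estimate} gives
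\begin{equation}\label{eq:dimM}
\dim_y\calM=\delta(S)+[P]\cdot v\ \ge\ r\seteq([P]-g+B\dv F^+)\cdot v .
\end{equation}

\smallskip\noindent
(ii) \emph{A vector bundle.} Let $X_f$ be the cone of the lift $\widehat P_1\to\widehat P_0$ of $f$. Then $H^0X_f=M$. Define $X$ by the triangle $X\to X_f\to F^+\to X[1]$. It has no cohomology in positive degrees, and $H^0X=U^+$. If $X_1$ is a module or is equal to $\widehat P$, then $\Ext^i(X_f,X_1)=0$ for $i\ge2$. Hence \eqref{eq:CY} gives
\[
\Ext^2(X,X_1)\simeq\Hom(X_1,F^+)^*,\qquad\Ext^{i}(X,X_1)=0\quad(i\ge3).
\]
If $Z$ is semistable, we also have $\Ext^i(X,Z)=0$ for $i\le0$, by \eqref{eq:vanish}.

The embedding $j$ is an element of $\Hom(\widehat P,F^+)^*\simeq\Ext^2(X,\widehat P)$. Complete it to a triangle $K\to X\to\widehat P[2]\to K[1]$. By functoriality, the induced map
\[
\Hom(P,Z)\to\Ext^2(X,Z)\simeq\Hom(Z,F^+)^*
\]
is the transpose of the injection $j\circ-\colon\Hom(Z,F^+)\to\Hom(Z,E)$, so it is surjective. Thus, for semistable $Z$, we have $\Ext^i(K,Z)=0$ for $i\ne1$, and there is an exact sequence
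\begin{equation}\label{eq:K}
\Ext^1(K,Z)\to\Hom(P,Z)\to\Hom(Z,F^+)^*\to0 .
\end{equation}
So the complex of vector bundles $\Hom_A(\overline K,\calZ)$ on $\calM$ has fiberwise cohomology only in degree $1$. This cohomology is a vector bundle $\calE$ of rank $r$, with
\begin{equation}\label{eq:class}
[\calE]=\sum_i([P]-g+B\dv F^+)_i\,[\calZ_i]\quad\text{in }K^0(\calM).
\end{equation}

\smallskip\noindent
(iii) \emph{A section.} The morphism $\widehat P[1]\to K$ induces $\calE\to\Hom_A(P,\calZ)$. Composing with the universal linear form $\iota$, we get a section $s$ of $\calE^*$. By \eqref{eq:K}, it vanishes at $(Z,\iota)$ if and only if $\iota=j\phi$ for some $\phi\colon Z\to F^+$. Such a $\phi$ lands in $S$ by \eqref{eq:vanish}. Its kernel is then semistable and contained in $\Ker\iota$, so $\phi$ is injective. Since $\dv Z=\dv S$, the only zero of $s$ is $y$.

By \eqref{eq:dimM}, some irreducible component $\calM_0\ni y$ has dimension at least $r$. As $y$ is an isolated zero of $s$, we have $\dim\calM_0=r$ and
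\[
\deg\bigl(c_r(\calE^*)\cap[\calM_0]\bigr)>0
\]
by \cite[\S14.1]{Ful98}.

Now apply the constructions of the bundle and the section to $g'$ and $j'$, on the same space $\calM$. By \eqref{eq:class} and the hypothesis, $[\calE']=[\calE]$. So the top Chern class of $\calE'^*$ is non-zero on $\calM_0$, and $s'$ has a zero $(Z,\iota)$. As above, this zero gives an injection $Z\to S'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
By \eqref{eq:point} and the injectivity of $\tB$, each $\psi_p$ is monic and has the stated polytope.

Suppose that $\psi_p$ and $\psi_{p'}$ have the same leading exponent $p+\tB d=p'+\tB d'$ for an order $\la$. Choose $\theta\in\Q^n$ close to $\la\circ\tB$, so that $d$ and $d'$ are its unique maxima on $\sfD(g)$ and $\sfD(g')$. Restriction to $J_{\rm ex}$ gives $g-Bd=g'-Bd'$.

Consider $\theta-s\rho$ for $s\ge0$. Except for finitely many rational values of $s$, it has unique maxima $d_s\in\sfD(g)$ and $d'_s\in\sfD(g')$, which are locally constant. When $s$ increases through an exceptional value, $d_s$ changes from $\dv F^+$ to $\dv F$, and similarly for $d'_s$. By Proposition~\ref{prop:wall}, the equality $g-Bd_s=g'-Bd'_s$ persists. For large $s$ we have $d_s=d'_s=0$. Hence $g=g'$, then $d=d'$, and finally $p=p'$.
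\end{proof}

For $h\in\Z^n$, choose injective modules $E_0,E_1$ such that $\hom(Z,E_0)-\hom(Z,E_1)=h\cdot\dv Z$ for all $Z$. Let $\check\sfD(h)$ be the convex hull of the dimension vectors of the submodules of the kernel of a generic map $E_0\to E_1$.

\begin{corollary}\label{cor:Fei}
Assume that $\calW$ is non-degenerate and that there is a reddening sequence.
\bna
\item\label{it:gt} $\New(\psi_p)=\New(\vartheta_p)$ for all $p\in\Z^J$.
\item\label{it:scale} $\sfD(kg)=k\,\sfD(g)$ for all $g\in\Z^n$ and $k\in\Z_{>0}$.
\item\label{it:pair} $\max_{v\in\sfD(g)}h\cdot v=\max_{v\in\check\sfD(h)}g\cdot v$ for all $g,h\in\Z^n$.
\ee
\end{corollary}

\begin{proof}
By Theorems~\ref{thm:theta}, \ref{thm:Qin} and \ref{thm:generic}, Lemma~\ref{lem:compare}\,\eqref{it:two} matches the $\psi_p$ with the theta functions. The labels agree, since $p$ is the only point $a$ of $\New(\psi_p)$, or of $\New(\vartheta_p)$, such that the polytope lies in $a+\tB\R^n_{\ge0}$. This proves \eqref{it:gt}, and \eqref{it:scale} follows from Theorem~\ref{thm:theta}\,\eqref{it:hom}.

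Let $Z$ be a generic kernel for $h$. By \cite[Theorem~3.6]{Fei23}, there is $k>0$ such that a generic cokernel $M$ for $kg$ satisfies
\[
\hom(M,Z)=k\max_{v\in\check\sfD(h)}g\cdot v .
\]
Every quotient $F$ of $M$ satisfies $h\cdot\dv F\le\hom(F,Z)\le\hom(M,Z)$. With \eqref{it:scale}, this gives the inequality $\le$ in \eqref{it:pair}. The same argument for $A^{\rm op}$ gives the opposite inequality.
\end{proof}

\section{Newton polytopes of global bases}

This section is devoted to the main theorem and its consequences.

\begin{theorem}\label{thm:main}
Let $\calU$ be $\calU(\ttb)$ for a positive braid $\ttb$ of simply-laced finite type, or $\CC[N^w]$ for an element $w$ of the Weyl group of a symmetrizable Kac--Moody algebra. Fix any seed of $\calU$.
\bna
\item\label{it:A} The global basis $\bfG$ is valuatively independent, and its elements are monic.
\item\label{it:B} There is a unique labeling $\bfG=\{G_p\}_{p\in\Z^J}$ such that $\New(G_p)=\New(\vartheta_p)$ for all $p$.
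\item\label{it:C} If the Cartan matrix is symmetric, then
\[
\New(G_p)=\New(\psi_p)=p+\tB\,\sfD(-p|_{J_{\rm ex}})
\]
for every non-degenerate potential with finite-dimensional Jacobian algebra.
\ee
\end{theorem}

\subsection{Bosonic extensions}
We begin with $\ttb=\ttc^{\ell+1}$. We recall from \cite{HL10} and \cite[\S\S4--5]{HL16} the seed of $K(\scrC_\ell)$ formed by Kirillov--Reshetikhin modules.

Consider the infinite quiver with vertices $(i,s)\in I\times\Z$, $s\not\equiv\epsilon_i\bmod2$, and arrows
\[
\xi_{ji}\colon(i,s)\to(j,s+1)\quad(j\sim i),\qquad\tau\colon(i,s)\to(i,s-2).
\]
Let $\widetilde A$ be its path algebra modulo the relations $\tau\xi_{ji}=\xi_{ji}\tau$ and $\sum_{j\sim i}\xi_{ij}\xi_{ji}=0$. Let $A$ be the quotient of $\widetilde A$ by the vertices with $s\notin[1,2\ell]$. It is the Jacobian algebra of the potential $\sum(-1)^{\epsilon_i}\tau\xi_{ij}\xi_{ji}$. It is finite-dimensional, and the potential is rigid, hence non-degenerate.

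The vertices of $A$ are the exchangeable indices of the seed. The Laurent expansion of a class in this seed is its truncated $q$-character, in which one keeps only the monomials in the variables \eqref{eq:Y}. Here
\[
x_{(i,s)}=\prod_{k>s}Y_{i,k},\qquad x^{\tB e_{(i,s)}}=A_{i,s}^{-1}\seteq Y_{i,s-1}^{-1}Y_{i,s+1}^{-1}\prod_{j\sim i}Y_{j,s},
\]
and the frozen variables are the products $\prod_kY_{i,k}$.

The next proof passes from quiver varieties to $\widetilde A$-modules through critical points of a function. This device is familiar from \cite{VV23}.

\begin{lemma}\label{lem:Nakajima}
Let $L(m)$ be a simple module in $\scrC_\ell$, and write $m=x^p$. Then $\New([L(m)])\subset\New(\psi_p)$.
\end{lemma}

\begin{proof}
Write $m=\prod Y_{i,k}^{\dim W_{i,k}}$ for vector spaces $W_{i,k}$. Let $\widetilde P_0$ and $\widetilde P_1$ be the projective $\widetilde A$-modules generated by copies of $W_{i,k}$ placed at $(i,k+1)$ and at $(i,k-1)$, respectively. Put $P_a=A\otimes_{\widetilde A}\widetilde P_a$. Then $[P_0]-[P_1]=-p|_{J_{\rm ex}}$. The space $\widetilde H\seteq\Hom(\widetilde P_1,\widetilde P_0)$ is finite-dimensional and maps onto $\Hom(P_1,P_0)$.

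Suppose that $m\,x^{\tB v}$ occurs in $[L(m)]$. By Theorem~\ref{thm:generic}, it suffices to show that the cokernel of every $f\in\widetilde H$ has a quotient with dimension vector $v$. This condition on $f$ is closed, and it is invariant under automorphisms of $\widetilde P_1$.

The arrows $\tau$ define a map $\tau\in\widetilde H$. Let $\widetilde H_0\subset\widetilde H$ be spanned by the maps given by paths in the arrows $\xi$. Since $\tau$ commutes with $\xi$, we have $\widetilde H=\tau\End(\widetilde P_1)+\widetilde H_0$. Hence the map
\[
\mathrm{Aut}(\widetilde P_1)\times\widetilde H_0\to\widetilde H,\qquad(u,\gamma)\mapsto(\tau-\gamma)u,
\]
has surjective differential at $(1,0)$, so it is dominant. We may therefore assume $f=\tau-\gamma$. Write $\gamma=\sum_cc\otimes\gamma_c$, where $c$ runs over $\xi$-paths from $(j,l+1)$ to $(i,k-1)$, and $\gamma_c\colon W_{i,k}\to W_{j,l}$.

Let $V$ be a graded space of dimension $v$. Consider linear maps
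\[
\xi_{ji}\colon V_{i,s}\to V_{j,s+1},\qquad\alpha\colon W_{i,k}\to V_{i,k+1},\qquad\beta\colon V_{i,k-1}\to W_{i,k},
\]
and put $\mu=(\mu_{i,s})$, where $\mu_{i,s}=(-1)^{\epsilon_i}\sum_{j\sim i}\xi_{ij}\xi_{ji}+\alpha\beta\colon V_{i,s}\to V_{i,s+2}$. A point of $\mu^{-1}(0)$ is called stable if the image of $\alpha$ generates $V$ under $\xi$. At stable points, $d\mu$ is surjective and $\GL_v$ acts freely. The quotient of the stable locus is the smooth graded quiver variety $\mathfrak M$. It has a projective map $\pi$ to the affine quotient $\mathfrak M_0$ of $\mu^{-1}(0)$, and $\beta=0$ on $\pi^{-1}(0)$. By Nakajima's theorem, the coefficient of $m\,x^{\tB v}$ in $[L(m)]$ is the number of direct summands of $R\pi_*\CC_{\mathfrak M}$ which are shifts of the skyscraper sheaf at $0$ (\cite[\S14]{Nak01}, \cite[\S3]{Nak11}; we use the transposed maps). So there is such a summand.

The invariant function $\Phi\seteq\sum_c\tr(\beta\,\xi_c\,\alpha\,\gamma_c)$ descends to $\mathfrak M_0$ and vanishes at $0$. The skyscraper sheaf has non-zero vanishing cycles for $\Phi$, and vanishing cycles commute with $R\pi_*$. Hence $\Phi\circ\pi$ has a critical point $(\xi,\alpha,0)$ on $\pi^{-1}(0)$. At this point there are Lagrange multipliers $\tau\colon V_{i,s+2}\to V_{i,s}$ with $d\Phi=\tr(\tau\,d\mu)$. The components of this equation along $\xi$ and $\beta$ are
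\[
\tau\xi_{ji}=\xi_{ji}\tau\qquad\text{and}\qquad\tau\alpha=\sum_c\xi_c\,\alpha\,\gamma_c .
\]
Together with $\mu=0$, the first equation makes $V$ an $\widetilde A$-module. By stability, $\alpha$ extends to a surjection $\widetilde P_0\to V$. By the second equation, this surjection kills the image of $\tau-\gamma$.
\end{proof}

\begin{proposition}\label{prop:boson}
For every $\ttb\in\ttB^+$, the global basis of $\calU(\ttb)$ is monic and valuatively independent in every seed.
\end{proposition}

\begin{proof}
First let $\ttb=\ttc^{\ell+1}$, and use the seed above. Every Laurent monomial $x^p$ has the form $m/z$, where $L(m)\in\scrC_\ell$ and $z$ is a frozen monomial. The elements $[L(m)]/z$ form $\bfG$, and $\New([L(m)]/z)\subset\New(\psi_p)$ by Lemma~\ref{lem:Nakajima}. By Theorems~\ref{thm:Qin} and \ref{thm:generic}, we can apply Lemma~\ref{lem:compare}\,\eqref{it:incl}. The constants in that lemma are $1$, because $x^p$ has coefficient $1$ on both sides. So $\bfG$ is monic and valuatively independent in this seed, hence in every seed by Lemma~\ref{lem:seed}.

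An arbitrary $\ttb$ is a prefix of an even power of the Garside element $\Delta$. Since $\Delta^2$ is a power of $\ttc$, a word for $\ttb$ extends to a word for some $\ttc^{\ell+1}$. By Theorem~\ref{thm:boson}\,\eqref{it:word}, a cluster of $\bbA(\ttb)$ is then part of a cluster of $\bbA(\ttc^{\ell+1})$. The global basis of $\bbA(\ttb)$ is part of that of $\bbA(\ttc^{\ell+1})$, so it is monic and valuatively independent in this cluster. Any finite subset of $\bfG$ is moved into it by multiplication by one frozen monomial. Lemma~\ref{lem:seed} completes the proof.
\end{proof}

\subsection{Unipotent cells}
We work in the coordinates $(t_k)$ of \S\ref{ss:cell}. Assume first that the Cartan matrix is symmetric.

Let $X$ be a nilpotent module over the preprojective algebra. A \emph{flag} is a chain of submodules $X=X_0\supset\dots\supset X_r=0$ such that $X_{k-1}/X_k$ is supported at $i_k$. Its \emph{type} is $a=(\dim X_{k-1}/X_k)_k$. Let $\calF_a(X)$ be the variety of flags of type $a$. The function $\varphi_X\in\CC[N]$ of \cite{GLS11} restricts to $\sum_a\chi(\calF_a(X))\,t^a$ on $N^w$.

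The termwise sum and intersection of two flags are flags, and their types add up to the sum of the two given types. Hence
\begin{equation}\label{eq:lattice}
\parbox{0.8\textwidth}{among the flags whose types maximize a given linear form, there is a smallest one and a largest one.}
\end{equation}
In particular, each vertex of the convex hull of the types is the type of exactly one flag. Thus
\begin{equation}\label{eq:flags}
\New(\varphi_X)=\conv\{a\mid\calF_a(X)\ne\emptyset\}.
\end{equation}

Let $C$ be an irreducible component of a nilpotent variety, and put $\varphi_C=\varphi_X$ for generic $X\in C$. By \cite{KS97}, $C$ labels a global basis element $G_C$ and a simple perverse sheaf $\mathcal P_C$ whose singular support contains $C$. The transition matrix between $(G_C)$ and $(\varphi_C)$ is unitriangular \cite{Bau12}. Both bases restrict to bases of $\CC[N(w)]$ \cite{GLS11,Kim12}, which are therefore indexed by the same set $\mathrm{Irr}_w$ of components.

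\begin{proposition}\label{prop:sym}
In symmetric type, we have $\New(G_C)=\New(\varphi_C)$ for $C\in\mathrm{Irr}_w$. The global basis of $\CC[N^w]$ is monic and valuatively independent.
\end{proposition}

\begin{proof}
The cluster in Theorem~\ref{thm:cell}\,\eqref{it:ansatz} comes from a cluster-tilting module whose stable endomorphism algebra is a finite-dimensional Jacobian algebra \cite{GLS12,BIRS11}. In this cluster, the $\varphi_C$ with $C\in\mathrm{Irr}_w$ are distinct generic characters (\cite[Theorems~4 and~5, and their proofs]{GLS12}, \cite{Pla13}). They are monic and valuatively independent by Theorem~\ref{thm:generic}.

The coefficient of $t^a$ in $G_C$ is the total multiplicity of the shifts of $\mathcal P_C$ in Lusztig's complex for the monomial $e_{i_r}^{(a_r)}\cdots e_{i_1}^{(a_1)}$. Every point $X$ of the singular support of this complex satisfies $\calF_a(X)\ne\emptyset$ \cite[Theorem~13.3]{Lus91}. So if the coefficient is non-zero, then $\calF_a(X)\ne\emptyset$ for all $X\in C$. By \eqref{eq:flags}, we get $\New(G_C)\subset\New(\varphi_C)$.

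Now Lemma~\ref{lem:compare}\,\eqref{it:incl} applies, and its constants are $1$ by Theorem~\ref{thm:cell}\,\eqref{it:string}. We pass from $\CC[N(w)]$ to $\CC[N^w]$ by dividing by frozen monomials.
\end{proof}

\begin{proposition}\label{prop:fold}
In every symmetrizable type, the global basis of $\CC[N^w]$ is valuatively independent, and its vertex coefficients in the coordinates $(t_k)$ are $\pm1$.
\end{proposition}

\begin{proof}
We use the following facts from \cite[Chapters~12--14]{Lus93}. The Cartan datum is obtained from a symmetric one with an admissible automorphism $\sigma$. Replacing each letter of our word by the block of vertices in the corresponding orbit gives a reduced word, of length $\tilde r$. The automorphism $\sigma$ permutes the positions in each block, and we identify $\Z^r$ with $(\Z^{\tilde r})^\sigma$. The global basis elements $G$ correspond bijectively to the $\sigma$-fixed global basis elements $\widetilde G$. For $a\in\Z^r$, the coefficient of $t^a$ in $G$ is the trace of an automorphism of finite order of a space whose dimension is the coefficient of $t^a$ in $\widetilde G$.

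By Theorem~\ref{thm:cell}\,\eqref{it:restr}, it suffices to treat the elements $G$ of the global basis of $\CC[N]$ with non-zero restriction. Then $\widetilde G$ has non-zero restriction too. Its Newton polytope is $\sigma$-stable. By Proposition~\ref{prop:sym}, it is a translate of a polytope \eqref{eq:flags}.

Let $\la$ be an order on $\Z^r$, and extend it to a $\sigma$-invariant linear form $\tilde\la$ on $\Z^{\tilde r}$. Let $\Pi$ be the face of $\New(\widetilde G)$ where $\tilde\la$ is maximal. We claim that $\Pi$ is a point. For a flag, let $\nu$ be the sum of the dimensions of its terms at the ends of the blocks. This is a $\sigma$-invariant linear function of the type. These terms determine the flag, because the letters in a block are distinct. Hence $\nu$ is strictly increasing for the inclusion of flags. By \eqref{eq:lattice}, $\nu$ has a unique minimum and a unique maximum on $\Pi$. Both are $\sigma$-fixed lattice points, and $\la$ takes the same value on them. So they coincide, which proves the claim.

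Thus $\Pi=\{a\}$ with $a\in\Z^r$. Since $\widetilde G$ is monic, $\LT_\la(G)=\pm t^a$. Suppose that two elements $G_1,G_2$ give the same $a$. Then $\widetilde G_1$ and $\widetilde G_2$ have the same leading exponent for any order close to $\tilde\la$. Hence $G_1=G_2$ by Proposition~\ref{prop:sym}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:boson} and \ref{prop:fold} and Lemma~\ref{lem:seed}, the basis $\bfG$ is valuatively independent in every seed. So is the theta basis, by Theorem~\ref{thm:theta}. Hence Lemma~\ref{lem:compare}\,\eqref{it:two} gives \eqref{it:B}. Corollary~\ref{cor:Fei} and Theorem~\ref{thm:generic} then give \eqref{it:C}.

For \eqref{it:A}, it remains to determine the signs in Proposition~\ref{prop:fold}. Use the cluster of Theorem~\ref{thm:cell}\,\eqref{it:ansatz}. By Lemma~\ref{lem:compare}\,\eqref{it:incl}, the vertex coefficients of $G_p$ are proportional to those of $\vartheta_p$, which are positive. So they all have the same sign, and this sign is $+$ by Theorem~\ref{thm:cell}\,\eqref{it:string}. Lemma~\ref{lem:seed} extends this to all seeds.
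\end{proof}

\begin{corollary}\label{cor:general}
In the setting of Theorem~\ref{thm:main}, the following hold.
\bna
\item For every convex set $\Pi\subset\R^J$, the space $\{u\in\calU\mid\New(u)\subset\Pi\}$ is spanned by a subset of $\bfG$. The same holds for intersections of such spaces taken in different seeds.
\item $G_p-\vartheta_p$ is a linear combination of theta functions whose Newton polytopes are properly contained in $\New(\vartheta_p)$.
\item For $G,G'\in\bfG$ and every order $\la$, there is a unique $G''\in\bfG$ with $\LT_\la(G'')=\LT_\la(G)\LT_\la(G')$. It occurs in $GG'$ with coefficient $1$.
\ee
\end{corollary}

\begin{proof}
Part (a) follows from \eqref{eq:VI}. Part (b) follows from \eqref{eq:VI} for theta functions, on comparing the coefficients of $x^p$. For (c), expand $GG'$ in $\bfG$ and compare leading terms.
\end{proof}

\begin{corollary}\label{cor:qchar}
Let $\g$ be of simply-laced finite type. Consider the simple modules $L(m)$ over its quantum loop algebra, where $m$ is a monomial in the $Y_{i,k}$ with $k\equiv\epsilon_i\bmod2$.
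\bna
\item For every order on the Laurent monomials in the $Y_{i,k}$, the leading monomial of the $q$-character $\chi_q(L(m))$ has multiplicity one and determines $L(m)$.
\item Suppose that $L(m)\in\scrC_\ell$ with $\ell$ large, and write $m=x^p$. Then the convex hull of the vectors $v$ such that $m\prod A_{i,s}^{-v_{i,s}}$ occurs in $\chi_q(L(m))$ is $\sfD(-p|_{J_{\rm ex}})$.
\ee
\end{corollary}

\begin{proof}
After a shift of the spectral parameter, any two such modules lie in some $\scrC_\ell$. For large $\ell$, truncation does not change their $q$-characters. Now apply Theorem~\ref{thm:main} to $\ttb=\ttc^{\ell+1}$.
\end{proof}

\begin{remark}
A cluster monomial is a theta function whose Newton polytope in its own cluster is a point. Thus Theorem~\ref{thm:main} contains the statement at $q=1$ that cluster monomials belong to the global basis, which is due to \cite{KKKO18,Qin17,Qin20,KKOP25a}. It extends that statement to every element of the basis.
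\end{remark}

\begin{thebibliography}{KKOP25b}

\bibitem[Bau12]{Bau12} P. Baumann, \emph{The canonical basis and the quiver with loop}, arXiv:1201.0303.

\bibitem[BKT14]{BKT14} P. Baumann, J. Kamnitzer and P. Tingley, \emph{Affine Mirkovi\'c--Vilonen polytopes}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{120} (2014).

\bibitem[BIRS11]{BIRS11} A. B. Buan, O. Iyama, I. Reiten and D. Smith, \emph{Mutation of cluster-tilting objects and potentials}, Amer. J. Math. \textbf{133} (2011).

\bibitem[CFM26]{CFM26} P. Cao, R. Fujita and K. Murakami, \emph{Partial $F$-invariants and cluster categorifications}, arXiv:2609.08781.

\bibitem[CMMM25]{CMMM25} M.-W. Cheung, T. Magee, T. Mandel and G. Muller, \emph{Valuative independence and cluster theta reciprocity}, arXiv:2505.09585.

\bibitem[DF15]{DF15} H. Derksen and J. Fei, \emph{General presentations of algebras}, Adv. Math. \textbf{278} (2015).

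\bibitem[DWZ08]{DWZ08} H. Derksen, J. Weyman and A. Zelevinsky, \emph{Quivers with potentials and their representations I: Mutations}, Selecta Math. \textbf{14} (2008).

\bibitem[Fei23]{Fei23} J. Fei, \emph{Tropical $F$-polynomials and general presentations}, J. Lond. Math. Soc. \textbf{107} (2023); arXiv:1911.10513.

\bibitem[FO20]{FO20} N. Fujita and H. Oya, \emph{Newton--Okounkov polytopes of Schubert varieties arising from cluster structures}, arXiv:2002.09912.

\bibitem[Ful98]{Ful98} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[GLS11]{GLS11} C. Geiss, B. Leclerc and J. Schr\"oer, \emph{Kac--Moody groups and cluster algebras}, Adv. Math. \textbf{228} (2011).

\bibitem[GLS12]{GLS12} C. Geiss, B. Leclerc and J. Schr\"oer, \emph{Generic bases for cluster algebras and the Chamber Ansatz}, J. Amer. Math. Soc. \textbf{25} (2012).

\bibitem[GY21]{GY21} K. Goodearl and M. Yakimov, \emph{Integral quantum cluster structures}, Duke Math. J. \textbf{170} (2021).

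\bibitem[GHKK18]{GHKK18} M. Gross, P. Hacking, S. Keel and M. Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem[HL10]{HL10} D. Hernandez and B. Leclerc, \emph{Cluster algebras and quantum affine algebras}, Duke Math. J. \textbf{154} (2010).

\bibitem[HL15]{HL15} D. Hernandez and B. Leclerc, \emph{Quantum Grothendieck rings and derived Hall algebras}, J. Reine Angew. Math. \textbf{701} (2015).

\bibitem[HL16]{HL16} D. Hernandez and B. Leclerc, \emph{A cluster algebra approach to $q$-characters of Kirillov--Reshetikhin modules}, J. Eur. Math. Soc. \textbf{18} (2016).

\bibitem[KKKO18]{KKKO18} S.-J. Kang, M. Kashiwara, M. Kim and S.-j. Oh, \emph{Monoidal categorification of cluster algebras}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem[Kas93]{Kas93} M. Kashiwara, \emph{The crystal base and Littelmann's refined Demazure character formula}, Duke Math. J. \textbf{71} (1993).

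\bibitem[KK19]{KK19} M. Kashiwara and M. Kim, \emph{Laurent phenomenon and simple modules of quiver Hecke algebras}, Compos. Math. \textbf{155} (2019).

\bibitem[KKOP24a]{KKOP24a} M. Kashiwara, M. Kim, S.-j. Oh and E. Park, \emph{Global bases for bosonic extensions of quantum unipotent coordinate rings}, arXiv:2406.13160.

\bibitem[KKOP24b]{KKOP24b} M. Kashiwara, M. Kim, S.-j. Oh and E. Park, \emph{Braid symmetries on bosonic extensions}, arXiv:2408.07312.

\bibitem[KKOP25a]{KKOP25a} M. Kashiwara, M. Kim, S.-j. Oh and E. Park, \emph{Monoidal categorification and quantum affine algebras III}, arXiv:2509.14552.

\bibitem[KKOP25b]{KKOP25b} M. Kashiwara, M. Kim, S.-j. Oh and E. Park, \emph{Faithful action of braid group on bosonic extensions}, arXiv preprint, December 2025.

\bibitem[KS97]{KS97} M. Kashiwara and Y. Saito, \emph{Geometric construction of crystal bases}, Duke Math. J. \textbf{89} (1997).

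\bibitem[Kel11]{Kel11} B. Keller, \emph{Deformed Calabi--Yau completions}, with an appendix by M. Van den Bergh, J. Reine Angew. Math. \textbf{654} (2011).

\bibitem[KY11]{KY11} B. Keller and D. Yang, \emph{Derived equivalences from mutations of quivers with potential}, Adv. Math. \textbf{226} (2011).

\bibitem[Kim12]{Kim12} Y. Kimura, \emph{Quantum unipotent subgroup and dual canonical basis}, Kyoto J. Math. \textbf{52} (2012).

\bibitem[KO21]{KO21} Y. Kimura and H. Oya, \emph{Twist automorphisms on quantum unipotent cells and dual canonical bases}, Int. Math. Res. Not. (2021).

\bibitem[Kin94]{Kin94} A. D. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. Oxford \textbf{45} (1994).

\bibitem[Li23]{Li23} L. Li, \emph{Nakajima's quiver varieties and triangular bases of rank-2 cluster algebras}, J. Algebra \textbf{634} (2023).

\bibitem[Lus91]{Lus91} G. Lusztig, \emph{Quivers, perverse sheaves, and quantized enveloping algebras}, J. Amer. Math. Soc. \textbf{4} (1991).

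\bibitem[Lus93]{Lus93} G. Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.

\bibitem[Mul16]{Mul16} G. Muller, \emph{The existence of a maximal green sequence is not invariant under quiver mutation}, Electron. J. Combin. \textbf{23} (2016).

\bibitem[Nak01]{Nak01} H. Nakajima, \emph{Quiver varieties and finite dimensional representations of quantum affine algebras}, J. Amer. Math. Soc. \textbf{14} (2001).

\bibitem[Nak04]{Nak04} H. Nakajima, \emph{Quiver varieties and $t$-analogs of $q$-characters of quantum affine algebras}, Ann. of Math. \textbf{160} (2004).

\bibitem[Nak11]{Nak11} H. Nakajima, \emph{Quiver varieties and cluster algebras}, Kyoto J. Math. \textbf{51} (2011).

\bibitem[Oya19]{Oya19} H. Oya, \emph{The Chamber Ansatz for quantum unipotent cells}, Transform. Groups \textbf{24} (2019).

\bibitem[Pla13]{Pla13} P.-G. Plamondon, \emph{Generic bases for cluster algebras from the cluster category}, Int. Math. Res. Not. (2013).

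\bibitem[Qin17]{Qin17} F. Qin, \emph{Triangular bases in quantum cluster algebras and monoidal categorification conjectures}, Duke Math. J. \textbf{166} (2017).

\bibitem[Qin20]{Qin20} F. Qin, \emph{Dual canonical bases and quantum subgroups}, arXiv:2003.13674.

\bibitem[Qin24]{Qin24} F. Qin, \emph{Bases for upper cluster algebras and tropical points}, J. Eur. Math. Soc. \textbf{26} (2024); arXiv:1902.09507.

\bibitem[SW21]{SW21} L. Shen and D. Weng, \emph{Cluster structures on double Bott--Samelson cells}, Forum Math. Sigma \textbf{9} (2021).

\bibitem[VV23]{VV23} M. Varagnolo and E. Vasserot, \emph{Critical convolution algebras and quantum loop groups}, arXiv:2302.01418.

\end{thebibliography}

\end{document}
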